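\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\e}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}

\begin{document}
\title{\textbf{Exact Slow Invariant Manifolds\\ for Nonlinear Moment Equations\\ and Relaxing Gases}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Gorban, Karlin and Zinovyev proposed to find the slow manifold of a kinetic system as a stable fixed point of the {\it film extension of the dynamics}. We carry out this proposal rigorously for quasilinear hyperbolic systems with stiff relaxation, for large smooth data, and without a cutoff in the wave number.

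For small Knudsen number we construct an exactly invariant Lipschitz graph over any Sobolev ball of hydrodynamic fields. It is the exponentially fast limit of a film started from local equilibrium, it attracts solutions with an asymptotic phase, and its asymptotic expansion is the Chapman--Enskog series. Under Onsager symmetry, such a manifold exists {\it if and only if} the linearized equations have a uniform spectral gap and a bounded closure at all wavelengths.

The examples are the nonlinear Grad equations, polyatomic gases and reacting flows. For the one-dimensional ten-moment Grad system, the manifold exists exactly when the collision frequency varies by a factor less than $5/2$ over the admitted states. The Mach number is not restricted.
\end{abstract}

\tableofcontents

\section{Introduction}

In this paper we construct exact nonlinear hydrodynamics for a class of kinetic systems. By this we mean a manifold that is parameterized by the hydrodynamic fields, consists of solutions of the full system, and attracts the other solutions on the kinetic time scale.

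The review \cite{GKZ} organizes the search for such manifolds around one principle. A trial manifold, the {\it film}, is moved by the flow, and a slow manifold is a stable fixed point of this motion. The stability is verified there for the linear part of the manifold at an equilibrium of a finite-dimensional system, where it amounts to a spectral gap. For nonlinear equations with space dependence the principle is offered as plausible, and the Grad equations are named among the systems for which persistence of invariant manifolds is unproved.

Three difficulties arise for these equations.
\begin{itemize}
\item The nonlinearity loses a derivative, and there is no smoothing. Differences of solutions are controlled only in a weaker norm than the solutions themselves.
\item Far from global equilibrium, the splitting into fast and slow modes depends on both the position and the wave vector.
\item The film needs boundary conditions. Short sound waves are damped at a rate of order $1/\e$, where $\e$ is the Knudsen number. Backward in time they leave a Sobolev ball within a few collision times.
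\end{itemize}
Theorem~\ref{main} overcomes these difficulties, and Theorem~\ref{nec} shows that its spectral assumptions are necessary.

Exact hydrodynamic manifolds were found for the {\it linearized} Grad equations by summation of the Chapman--Enskog series \cite{GK96,KG02}. For the nonlinear Grad equations, \cite{KG02} and the survey \cite{GK14} give approximate manifolds and sums of subseries. Palin and Radkevich \cite{PR} constructed an attracting ``Chapman projection'' for moment systems with small initial data, under solvability conditions for a matrix Riccati equation. Recently Kogelbauer \cite{Kog} constructed a nonlinear hydrodynamic manifold for a BGK-type equation with one conservation law. His result concerns a continuum of velocities, which we do not treat. It holds near a global Maxwellian, with slow amplitudes confined below a critical wave number. Our manifold is a graph over fields of large amplitude that contain all wave numbers.

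The {\it singular limit} of hyperbolic relaxation systems is well understood \cite{CLL,Yong}, but that theory gives asymptotic expansions rather than invariant manifolds. {\it Geometric singular perturbation theory} \cite{Fen} has infinite-dimensional versions for differentiable semiflows \cite{BLZ} and for semilinear evolution equations \cite{HK}. Neither allows the loss of derivatives met here. Shatah and Zeng \cite{SZ} allow such a loss for the stable and unstable manifolds of an equilibrium.

We use several known ideas: making the domain overflowing \cite{Fen}, cone estimates \cite{FST}, Lyapunov matrices that depend on the wave vector \cite{LS}, and the combination of bounds in a high norm with contraction in a low norm \cite{Kato}. The main new step is the boundary condition of Section~\ref{film}. We add a term of size $1/\e$ that vanishes in the region of interest. It is not a small perturbation, but it is {\it monotone} in the slow variables, and so it does not narrow the spectral gap.

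The numbered sections contain the general theory with proofs. Specific equations are treated in the Examples.

\section*{Notation and standard facts}

\begin{itemize}
\item Fields are real functions on the torus $\mathbb T^d$. The $L^2$ norm and scalar product are $\|\cdot\|$ and $(\cdot,\cdot)$. We put $J_\tau=(1-\tau^2\Delta)^{1/2}$, $J=J_1$, $\|w\|_m=\|J^mw\|$ and $\langle\xi\rangle=(1+|\xi|^2)^{1/2}$. An integer $s>d/2+1$ is fixed.
\item The state space is $Y\oplus Z=\RR^n\oplus\RR^r$, with projectors $\pi_Y,\pi_Z$ and components $w^Y,w^Z$. For a matrix, $\re X=(X+X^*)/2$.
\item $C_0$ denotes constants that depend only on the system and on the data $K,s,a,b$ below. Constants $C$ may also depend on the radius $R$. Neither depends on $\e$, on the parameter $\eta$ below, or on the length of a time interval.
\item We use the Moser estimates and the interpolation inequalities
\[
\|w\|_{m-1}\le\|w\|^{1/m}\|w\|_m^{1-1/m},\qquad
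\|w\|_\infty\le C_0\|w\|^{\theta_0}\|w\|_{s-1}^{1-\theta_0},
\]
where $\theta_0=1-d/(2s-2)>0$.
\item A linear symmetrizable hyperbolic system with Lipschitz coefficients and symmetrizer, plus a bounded operator, is well posed in $L^2$. Its bounded weak solutions are continuous in $L^2$. A quasilinear symmetrizable system is locally well posed in $H^s$, and its solution continues while it is bounded in $H^s$ and has values in a compact subset of the state domain \cite{Kato,BS}.
\item If $\Pi$ is the nearest point projection on a closed convex set in a Hilbert space, then $\Pi$ and $1-\Pi$ are $1$-Lipschitz. The map $1-\Pi$ is monotone and is the gradient of half the squared distance to the set \cite{Mor}.
\end{itemize}

\section{\textbf{Relaxation systems and their slow manifolds}}

\subsection{\textbf{The equations}}

Let $U=(y,z)$, where $y$ are the hydrodynamic variables and $z$ is the deviation from local equilibrium. We consider
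\begin{equation}\label{sys}
\partial_tU+\A(U)=-\frac1\e\,(0,B(U)z),\qquad \A(U)=\sum_{j=1}^dA_j(U)\partial_jU .
\end{equation}
Put
\[
A(U,\xi)=\sum_j\xi_jA_j(U),\qquad M(U,\xi)=\diag(0,-B(U))-iA(U,\xi).
\]
A small wave with wave vector $k$ on a constant state $U=(y,0)$ obeys $\e\dot w=M(U,\e k)w$.

Let $K\subset\RR^n$ be a compact convex set of hydrodynamic states with nonempty interior. We impose three conditions.

\medskip\noindent
{\bf (H1)} {\it Hyperbolicity.} Near $K\times\{0\}$ the coefficients are smooth, and there is a smooth symmetric positive definite $S(U)$ such that all $SA_j$ are symmetric. The eigenvalues of $A(U,\xi)$, $\xi\ne0$, have locally constant multiplicities.

\medskip\noindent
{\bf (H2)} {\it Spectral gap.} There are $0<\alpha<\beta$ such that, for $U\in K\times\{0\}$, the eigenvalues of $B(U)$ have real parts at least $\beta$, and no eigenvalue of $M(U,\xi)$, $\xi\in\RR^d$, has its real part in $(-\beta,-\alpha)$.

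\medskip
Let $E_+$ (slow) and $E_-$ (fast) be the spectral subspaces of $M$ to the right and to the left of the gap, with projectors $P_\pm$. By continuity from $\xi=0$, their dimensions are $n$ and $r$.

\medskip\noindent
{\bf (H3)} {\it Transversality.} Uniformly in $U\in K\times\{0\}$ and $\xi$, we have $|w^Z|\le C_0|w^Y|$ on $E_+$ and $|w^Y|\le C_0|w^Z|$ on $E_-$.

\medskip
Thus $E_+$ is the graph of a bounded matrix $\varphi(U,\xi)$. This matrix is the exact closure of the linearized equations.

{\it Onsager symmetry} means that $S\diag(0,B)$ is symmetric at $z=0$. In this case the first inequality in (H3) implies the second. Indeed, $S$ is then block diagonal and $SM$ is symmetric. Hence $E_-$ is the annihilator of $E_+$ for the bilinear form $v^TSw$, and it is given by $w^Y=-S_Y^{-1}\varphi^TS_Zw^Z$, where $S=\diag(S_Y,S_Z)$.

\subsection{\textbf{The invariance equation and the theorems}}

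For a graph $z=\Phi(y)$ the invariance equation is
\begin{equation}\label{inv}
B(U)\Phi=\e\,[\,D\Phi(y)\A^Y(U)-\A^Z(U)\,],\qquad U=(y,\Phi(y)).
\end{equation}
Since $B(y,0)$ is invertible, (\ref{inv}) has a unique formal solution $\sum_{j\ge1}\e^j\Phi_j$, where the $\Phi_j$ are nonlinear differential operators. This is the {\it Chapman--Enskog series}. We seek a true invariant graph over
\[
\D=\{y\in H^s:\ \|y\|_s\le R,\ y(x)\in K\text{ for all }x\}.
\]

\begin{theorem}\label{main}
Assume {\rm(H1)--(H3)} and let $\alpha<a<b<\beta$. There are $C_0,\theta>0$ such that for every $R\ge1$ there are $C,\eta_1,\e_0>0$ and maps $\Phi=\Phi_\e:\D\to H^s$, $0<\e<\e_0$, with the following properties.
\begin{enumerate}
\item[\rm(i)] {\rm Bounds.} $\|\Phi(y)\|_s\le C_0(\|y\|_s+1)$, $\|\Phi(y)\|\le C\e$, and $\|\Phi(y)-\Phi(\bar y)\|\le C_0\|y-\bar y\|$.
\item[\rm(ii)] {\rm Invariance and stability.} Let $y(0)\in\D$, $\|z(0)\|_s\le R+\|\Phi(y(0))\|_s$ and $\|z(0)\|_\infty\le\eta_1$. As long as $y(t)\in\D$, the $H^s$ solution of {\rm(\ref{sys})} continues to exist, and
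\[
\|z(t)-\Phi(y(t))\|\le C_0e^{-bt/\e}d_0,\qquad d_0=\|z(0)-\Phi(y(0))\|.
\]
In particular, a solution that starts on the graph stays on it while $y(t)\in\D$.
\item[\rm(iii)] {\rm Slowness.} Two solutions that lie on the graph during $[0,t]$ satisfy
$\|U(t)-\bar U(t)\|\ge C_0^{-1}e^{-at/\e}\|U(0)-\bar U(0)\|$.
\item[\rm(iv)] {\rm Asymptotic phase.} Let a solution as in {\rm(ii)} satisfy $\|U(t)\|_{s+1}+1\le R/C_0$ and $\dist(y(t,x),\partial K)\ge1/R$ on $[0,T]$. Then a solution $\bar U$ of {\rm(\ref{sys})} on the graph satisfies $\|U(t)-\bar U(t)\|\le C_0e^{-bt/\e}d_0$ on $[0,T]$.
\item[\rm(v)] {\rm Long waves.} For each $y\in\D\cap C^\infty$ and each $m\ge1$,
\[
\Big\|\Phi_\e(y)-\sum_{j=1}^m\e^j\Phi_j(y)\Big\|_{s-1}=O(\e^{m+1}).
\]
\item[\rm(vi)] {\rm Waves of any length.} For $y,\bar y\in\D$,
\[
\|\Phi(y)-\Phi(\bar y)-\varphi((\bar y(x),0),-i\e\nabla)(y-\bar y)\|\le C\e^\theta\|y-\bar y\|.
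\]
\end{enumerate}
Moreover, the film $\Phi^T$ of Section~{\rm\ref{film}}, which starts from the local equilibrium manifold $z=0$, exists over all of $\D$ for $T\ge C_0\e$, and
\begin{equation}\label{conv}
\sup_{y\in\D}\|\Phi^T(y)-\Phi(y)\|\le Ce^{-bT/\e}.
\end{equation}
\end{theorem}

\begin{theorem}\label{nec}
Assume {\rm(H1)} and Onsager symmetry. Suppose that for some $0<a<b$ the assertion of Theorem~{\rm\ref{main}} holds with properties {\rm(i)--(iv)}. Then {\rm(H2)} holds with $(\alpha,\beta)=(a,b)$, and {\rm(H3)} holds.
\end{theorem}

Motions on the graph obey the closed equation $\partial_ty+\A^Y(y,\Phi(y))=0$. They are exact solutions of (\ref{sys}), so they inherit its conservation laws and any entropy inequality it has. Property (ii), applied to each point of a nearby film, is the nonlinear form of the stability principle of \cite{GKZ}.

\section{\textbf{Decomposition of motions at all wavelengths}}

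\subsection{\textbf{Lyapunov forms for the slow and the fast modes}}

Let $\K_\delta$ be the closed $\delta$-neighborhood of $K\times\{0\}$. It is convex. For $m=0,1$, let $\mathsf S^m$ be the class of smooth matrices $p(U,\xi)$, $U\in\K_{4\delta}$, such that $p(U,-\xi)=\overline{p(U,\xi)}$ and
\[
|p|=O(\langle\xi\rangle^m),\qquad|\partial_\xi p|=O(\langle\xi\rangle^{m-1}),
\]
with bounds of the same form for every derivative in $U$. Fix $a'\in(\alpha,a)$ and $b'\in(b,\beta)$.

\begin{lemma}\label{symb}
For small $\delta$ there are $W_\pm,L_\pm,D_\pm\in\mathsf S^0$ such that
\begin{gather}
L_\pm W_\pm=P_\pm,\qquad W_-L_+=0,\qquad W_+^*W_+L_+=W_+^*,\label{alg}\\
W_+(U,0)=L_+(U,0)=\pi_Y,\label{zero}\\
\re\big(W_+^*W_+(M+a')\big)=D_+^*D_+,\quad
\re\big(W_-^*W_-(M+b')\big)=-D_-^*D_- .\label{lyap}
\end{gather}
The maps that send $w$ to $(W_+w,W_-w)$, to $(w^Y,W_-w)$ and to $(w^Z,W_+w)$ have left inverses in $\mathsf S^0$. Also $\varphi\in\mathsf S^0$.
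\end{lemma}

\begin{proof}
For large $|\xi|$ write $\xi=\omega/\tau$ with $|\omega|=1$. The matrix $\tau M=-iA(U,\omega)+\tau\diag(0,-B)$ is smooth up to $\tau=0$. Let $c_l(U,\omega)$ be the distinct eigenvalues of $A(U,\omega)$, and let $Q_l$ be the spectral projector of $\tau M$ for the eigenvalues near $-ic_l$. By (H1) these objects are smooth, and $(\tau M+ic_l)Q_l=0$ at $\tau=0$. Therefore
\[
M=-i|\xi|\sum_lc_lQ_l+\widetilde M,\qquad \widetilde M=\sum_l\tau^{-1}(\tau M+ic_l)Q_l,
\]
where $\widetilde M$ is smooth up to $\tau=0$ and commutes with each $Q_l$. On the range of $Q_l$, the matrices $M$ and $\widetilde M$ differ by an imaginary scalar.

By compactness, the real parts of the spectrum avoid $[-b',-a']$ for $U\in\K_{4\delta}$ if $\delta$ is small. The projectors $P_\pm$ are smooth in $(U,\xi)$, and in $(U,\omega,\tau)$ up to $\tau=0$. Hence $P_\pm\in\mathsf S^0$, and (H3) extends to $\K_{4\delta}$ for small $\delta$.

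Define
\begin{align*}
G_0={}&2a'\int_{-\infty}^0e^{2a't}(e^{tM}P_+)^*e^{tM}P_+\,dt+2\int_0^\infty e^{2b't}(e^{tM}P_-)^*e^{tM}P_-\,dt,\\
G={}&\chi G_0+(1-\chi)\sum_lQ_l^*G_0Q_l,\qquad \Theta=\chi+(1-\chi)\sum_lQ_l^*Q_l .
\end{align*}
Here $0\le\chi(|\xi|)\le1$ is a smooth cutoff equal to $1$ on a large ball. In $Q_l^*G_0Q_l$ the scalar phases cancel, so $M$ may be replaced by $\widetilde M$. Thus $G$ and $\Theta$ belong to $\mathsf S^0$ and are uniformly positive definite, and $P_+^*GP_-=0$. Integration of the $t$-derivatives of the integrands gives
\[
\re\big(P_+^*GP_+(M+a')\big)=a'P_+^*\Theta P_+,\qquad
\re\big(P_-^*GP_-(M+b')\big)=-P_-^*\Theta P_- .
\]
Put $W_\pm=G^{1/2}P_\pm$, $L_\pm=P_\pm G^{-1/2}$, $D_+=(a'\Theta)^{1/2}P_+$ and $D_-=\Theta^{1/2}P_-$. Then (\ref{alg}) and (\ref{lyap}) hold. At $\xi=0$ we have $P_+=\pi_Y$, and $G$ has the form $\diag(1,H(U))$. This gives (\ref{zero}).

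By (H3), each of the three maps, call it $X$, is uniformly injective. So $(X^*X)^{-1}X^*\in\mathsf S^0$. The left inverse of the second map, applied to $(w^Y,0)$, gives $\varphi$.
\end{proof}

\subsection{\textbf{From symbols to operators}}

Let $V,V'$ be fields with values in $\K_{3\delta}$ and $H^s$ norms at most $R'$. The number $R'$ will be a fixed multiple of $R$. For $w=\sum_kw_ke^{ik\cdot x}$ put
\[
\Op_V(p)w=\sum_kp(V(x),\e k)w_ke^{ik\cdot x}.
\]
We write $\hat p$ when $V$ is understood. In this notation, (\ref{sys}) reads $\e\partial_tU=\Op_U(M)U$. We need an elementary version of the semiclassical calculus.

\begin{lemma}\label{calc}
Let $p\in\mathsf S^0$ and $q\in\mathsf S^1$. Operator norms are taken in $L^2$.
\begin{enumerate}
\item[\rm(a)] $\|\hat p\|\le C_0$ and $\|\Op_V(p)-\Op_{V'}(p)\|\le C_0\|V-V'\|_\infty$.
\item[\rm(b)] The operators $\hat p\hat q-\widehat{pq}$, $(\hat p)^*\hat q-\widehat{p^*q}$ and $(\hat q)^*-\widehat{q^*}$ have norms at most $C\e$.
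\item[\rm(c)] $\|[J_\tau^s,\hat p]w\|\le C\tau\|J_\tau^{s-1}w\|$ for $0<\tau\le1$.
\item[\rm(d)] If $p(U,0)=0$, then
\begin{gather*}
\|\hat pw\|_\infty\le C_0\e\|w\|_s,\qquad\|[J^s,\hat p]w\|\le C\e\|w\|_s,\\
\|(\Op_V(p)-\Op_{V'}(p))w\|\le C_0\e\|V-V'\|\,\|w\|_s .
\end{gather*}
\end{enumerate}
\end{lemma}

\begin{proof}
Cut off the symbols outside $\K_{3\delta}$ and expand them in Fourier series in $U$ on a large cube: $p=\sum_\ell e^{i\ell\cdot U}p_\ell(\xi)$. The symbol bounds of $p_\ell$ decrease faster than any power of $|\ell|$, whereas $\|e^{i\ell\cdot V}\|_s\le C\langle\ell\rangle^s$. So it suffices to treat single terms. Statement (a) follows from $|e^{i\ell\cdot V}|=1$ and $|e^{i\ell\cdot V}-e^{i\ell\cdot V'}|\le|\ell||V-V'|$.

For a scalar function $c$ we have $\sum_m|m||c_m|\le C_0\|c\|_s$. Up to the symbol bounds,
\[
|p_\ell(\xi)-p_\ell(\xi')|\langle\xi'\rangle+|q_\ell(\xi)-q_\ell(\xi')|\le C_0|\xi-\xi'|.
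\]
For the first term, use the mean value theorem if $|\xi-\xi'|\le\langle\xi'\rangle/2$, and boundedness otherwise. Hence the Fourier kernels of $[\hat p_\ell,c]\hat q_{\ell'}$ and $[\hat q_\ell,c]$ are bounded by $C_0\e|m||c_m|$, where $m=k-k'$. Young's inequality gives (b).

The kernel of $[J^s_\tau,c]$ is bounded by $C_0(\tau|m|\langle\tau k'\rangle^{s-1}+\tau^s|m|^s)|c_m|$. Since $\sum_k|w_k|\le C_0\tau^{-d/2}\|J_\tau^{s-1}w\|$ and $s-d/2>1$, Young's inequality gives (c).

In (d) we have $|p_\ell(\e k)|\le C_0\e|k|$. Thus $\|\hat p_\ell w\|_\infty+\|\hat p_\ell w\|_{s-1}\le C_0\e\|w\|_s$, and the three bounds follow as in (a) and (c).
\end{proof}

By (\ref{zero}), part (d) applies to $W_+-\pi_Y$ and $L_+-\pi_Y$. In particular, $\hat W_+$ and $\hat L_+$ have norms at most $C_0$ in $H^s$ for small $\e$. Write $w_\pm=\hat W_\pm w$. For small $\e$, the left inverses of Lemma~\ref{symb} give
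\begin{equation}\label{norms}
\|w\|\le C_0\min\{\|w_+\|+\|w_-\|,\ \|w^Y\|+\|w_-\|,\ \|w^Z\|+\|w_+\|\}.
\end{equation}

\subsection{\textbf{Two-point estimates}}

Let $0<\eta\le\delta$ be small. Call a path $V(t)$ {\it admissible} if it is Lipschitz in $(t,x)$ and
\begin{equation}\label{adm}
\|V\|_s\le R',\qquad V(t,x)\in\K_{3\delta},\qquad\|V^Z\|_\infty+\e\|\partial_tV\|_\infty\le\eta .
\end{equation}
Take the operators along such a path, and let $\e\partial_tw=\hat Mw+F$ with $w\in C_tL^2$ and $F\in L_t^\infty L^2$. For small $\e$ we claim that
\begin{align}
\frac\e2\frac d{dt}\|w_+\|^2&\ge-a'\|w_+\|^2+(\hat W_+F,w_+)-C_0(\eta+\sqrt\e)\|w\|^2,\label{ep}\\
\frac\e2\frac d{dt}\|w_-\|^2&\le-b'\|w_-\|^2+(\hat W_-F,w_-)+C_0(\eta+\sqrt\e)\|w\|^2.\label{em}
\end{align}
Indeed, for $w$ smooth in $x$, Lemma~\ref{calc}(b) and (\ref{lyap}) give
\[
(\hat W_+(\hat M+a')w,w_+)=\|\hat D_+w\|^2+O(\e)\|w\|^2,
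\]
and Lemma~\ref{calc}(a) gives $\e\|\partial_t\hat W_+\|\le C_0\eta$. The fast part is treated in the same way. Friedrichs mollification extends the inequalities to all such $w$.

There is also a pointwise estimate. At $\xi=0$, (\ref{lyap}) gives $\re(HB)\ge b'H$. Differentiating $z\cdot H(V)z$, we find for small $\eta$ that the solutions of $\e\partial_tz=-B(V)z+f$ satisfy
\begin{equation}\label{ode}
|z(t,x)|\le C_0|z(t_0,x)|+\frac{C_0}\e\int_{t_0}^te^{-b(t-t')/\e}|f(t',x)|\,dt'.
\end{equation}

\begin{lemma}\label{two}
There are $\mu_0,T_0>0$, independent of $R'$, with the following property for small $\e$. Let $V$ be admissible and let $w\in C([t_0,t_1];L^2)$ solve
\[
\e\partial_tw=\hat Mw+\hat L_+g+f,
\]
where, with $\Lambda=0$ or $\Lambda=a$,
\[
\|g\|\le a\|w_+\|,\qquad(g,w_+)\ge\Lambda\|w_+\|^2,\qquad\|f\|\le\kappa\|w\|+\psi(t).
\]
Let $\mu=\kappa+\eta+\sqrt\e\le\mu_0$ and $a-\Lambda\le\lambda\le b$. Put $|w|_t=e^{\lambda t/\e}\|w(t)\|$, $X=\sup_t|w|_t$ and $\Psi=\sup_te^{\lambda t/\e}\psi(t)$. Then
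\begin{align}
X&\le C_0(|w_-|_{t_0}+|w^Y|_{t_1}+\Psi),\label{A}\\
X&\le C_0(|w^Z|_{t_0}+|w^Y|_{t_1}+\Psi)\qquad\text{if }t_1-t_0\ge T_0\e,\label{B}\\
|w_-|_t&\le|w_-|_{t_0}+C_0(\mu X^2+\Psi X)^{1/2}.\label{Cc}
\end{align}
\end{lemma}

\begin{proof}
By (\ref{alg}) and Lemma~\ref{calc}(b), we have $\|\hat W_-\hat L_+g\|\le C\e\|w\|$ and
\[
(\hat W_+\hat L_+g,w_+)\ge(g,w_+)-C\e\|w\|^2\ge\Lambda\|w_+\|^2-C\e\|w\|^2 .
\]
Let $\gamma=\min(a-a',b'-b)$ and $E=C_0(\mu X^2+\Psi X)^{1/2}$. Integrate (\ref{ep}) backward and (\ref{em}) forward:
\[
|w_+|_t\le e^{-\gamma(t_1-t)/\e}|w_+|_{t_1}+E,\qquad
|w_-|_t\le e^{-\gamma(t-t_0)/\e}|w_-|_{t_0}+E .
\]
This contains (\ref{Cc}). By (\ref{norms}),
\[
X\le C_0(|w_+|_{t_1}+|w_-|_{t_0}+E),\qquad
|w_+|_{t_1}\le C_0(|w^Y|_{t_1}+|w_-|_{t_0}+E).
\]
For small $\mu_0$ the resulting multiple of $E$ is at most $X/2+C_0\Psi$, and (\ref{A}) follows. Again by (\ref{norms}),
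\[
|w_-|_{t_0}\le C_0(|w^Z|_{t_0}+|w_+|_{t_0})\le C_0(|w^Z|_{t_0}+e^{-\gamma T_0}X+E).
\]
Insert this in (\ref{A}), and take $T_0$ large and $\mu_0$ small. This gives (\ref{B}).
\end{proof}

\section{\textbf{Film extension with an overflowing boundary}}\label{film}

\subsection{\textbf{A monotone term in place of boundary conditions}}

We choose the parameters in the order $R_0,R_1,R',\eta,\eta_1,\e_0$. Each of the radii $R<R_0<R_1<R'$ is a sufficiently large multiple of the preceding one, with a factor of type $C_0$. The last three parameters are sufficiently small.

The set
\[
\B=\{h\in H^s:\ \|h\|_s\le R_1,\ h(x)\in\K_{2\delta}\}
\]
is convex and compact in $L^2$. Let $\Pi$ be the $L^2$ projection on $\B$, and let $N=1-\Pi$. We move the film by the system
\begin{equation}\label{mod}
\e\partial_tU=\Op_U(M)U+a\Op_U(L_+)N(v),\qquad v=\Op_U(W_+)U .
\end{equation}
By Lemma~\ref{calc}(d), $\|v-\pi_YU\|_\infty\le C\e$ and $\|v\|_s\le C_0\|U\|_s$. Therefore
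\begin{equation}\label{off}
N(v)=0\quad\text{if }\|U\|_s\le R_0\text{ and }\dist(y(x),K)\le\delta\text{ for all }x .
\end{equation}
In this region (\ref{mod}) is the original system. Outside it, the added term pulls the slow component toward $\B$ backward in time.

\begin{lemma}\label{diff}
Let $U$ and $\bar U$ be admissible. Suppose that $\bar U$ solves {\rm(\ref{mod})}, and that $U$ solves it with a residual $f_0$. Then Lemma~{\rm\ref{two}} applies to $w=U-\bar U$, with $V=\bar U$, $\Lambda=0$, $\kappa=C_0\eta+\sqrt\e$ and $\psi=\|f_0\|$.
\end{lemma}

\begin{proof}
First,
\[
\|(\Op_U(M)-\Op_{\bar U}(M))U\|\le C_0(\|z\|_\infty+\e\|\nabla U\|_\infty)\|w\|\le(C_0\eta+C\e)\|w\|.
\]
Next, $N(v)$ is bounded in $H^s$, so Lemma~\ref{calc}(d) gives
\[
\|v-\bar v-w_+\|+\|(\Op_U(L_+)-\Op_{\bar U}(L_+))N(v)\|\le C\e\|w\|.
\]
The difference of the added terms is therefore $\hat L_+g+O(\e)\|w\|$, where
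\[
g=a\,[N(\bar v+w_+)-N(\bar v)].
\]
Since $N$ is $1$-Lipschitz and monotone, $\|g\|\le a\|w_+\|$ and $(g,w_+)\ge0$.
\end{proof}

The added term has almost no fast component. This gives a bound that does not involve $R_1$ or $R'$.

\begin{lemma}\label{high}
An admissible solution $U$ of {\rm(\ref{mod})} is continuous in $H^s$. With $V=U$ and $t\ge t_0$ it satisfies
\begin{align*}
\|(J^sU)_-(t)\|&\le C_0e^{-b(t-t_0)/\e}\|U(t_0)\|_s+1,\\
\|U(t)\|_s&\le C_0\big(\|y(t)\|_s+e^{-b(t-t_0)/\e}\|U(t_0)\|_s+1\big).
\end{align*}
\end{lemma}

\begin{proof}
The field $w=J^sU$ solves $\e\partial_tw=\hat Mw+F$, where
\[
F=[J^s,\hat M]U+a[J^s,\hat L_+]N(v)+a\hat L_+J^sN(v).
\]
Lemma~\ref{calc}(c), applied to $A_j(V)$ and $B(V)$, gives
\begin{equation}\label{comm}
\|[J^s,\hat M]U\|\le C\e\|U\|_s+C\|U^Z\|_{s-1}.
\end{equation}
So $F$ is bounded in $L^2$, and $w$ is continuous in $L^2$. Since $W_-L_+=0$ and $\|z\|_{s-1}\le C\eta^{1/s}$, we have $\|\hat W_-F\|\le C(\e+\eta^{1/s})$. Now (\ref{em}) gives
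\[
\frac\e2\frac d{dt}\|w_-\|^2\le-b\|w_-\|^2+C(\sqrt\e+\eta^{1/s}).
\]
For small $\eta$ and $\e$ this proves the first bound. The second follows from (\ref{norms}).
\end{proof}

\subsection{\textbf{The film remains a graph}}

We use the film extension in its geometric form. The film at time $T$ consists of the end points of the admissible solutions of (\ref{mod}) that started on $z=0$ a time $T$ earlier.

\begin{lemma}\label{exist}
For $T\ge T_0\e$ and $y_1\in\D$, the system {\rm(\ref{mod})} has exactly one admissible solution on $[-T,0]$ such that
\begin{equation}\label{bc}
z(-T)=0,\qquad y(0)=y_1 .
\end{equation}
This solution satisfies
\begin{equation}\label{small}
\|z\|\le C\e,\qquad\|z\|_\infty+\e\|\partial_tU\|_\infty\le C\e^{\theta_0}.
\end{equation}
\end{lemma}

\begin{proof}
Uniqueness follows from Lemma~\ref{diff} and (\ref{B}). Existence takes four steps.

\medskip\noindent{\bf Step 1.} {\it A linear problem.}
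Fix an admissible $V$ and a measurable path $h(t)\in\B$. We show that
\begin{equation}\label{lin}
\e\partial_tU=\hat MU+a\hat L_+(\hat W_+U-h)
\end{equation}
has a unique solution in $C([-T,0];H^s)$ that satisfies (\ref{bc}).

By Lemma~\ref{calc}(b), and (c) with $\tau=\e$, the homogeneous equation for $w=J_\e^sU$ is
\begin{equation}\label{hom}
\e\partial_tw=(\hat M+a\hat P_++\mathcal E(t))w,\qquad\|\mathcal E(t)\|\le C\e .
\end{equation}
Let $\mathcal U$ be its $L^2$ propagator from $-T$ to $0$. Lemma~\ref{two} applies with $g=aw_+$, $\Lambda=a$ and $\lambda=0$. By (\ref{B}), the operator $\pi_Y\mathcal U\pi_Y$ is bounded below on $L^2(\mathbb T^d;Y)$.

By Lemma~\ref{calc}(b), $\mathcal U^*$ is the propagator of an equation of the form (\ref{hom}) along the reversed path, with $M^*$ and $P_+^*$ in place of $M$ and $P_+$. The matrix $M^*$ belongs to the system with coefficients $-A_j^T$ and $B^T$. That system has the symmetrizer $S^{-1}$, the slow projector $P_+^*$, the slow subspace $E_-^\perp$ and the fast subspace $E_+^\perp$. So it also satisfies (H1)--(H3), and we take $\delta,\mu_0,T_0$ suitable for both systems. Then $\pi_Y\mathcal U^*\pi_Y$ is bounded below as well. Hence $\pi_Y\mathcal U\pi_Y$ is invertible, and Duhamel's formula solves the problem uniquely.

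\medskip\noindent{\bf Step 2.} {\it A bound in $H^s$.}
Let $X_s=\sup_t\|U(t)\|_s$. Apply (\ref{B}) to $J^sU$ with $\Lambda=a$ and $\lambda=0$. By (\ref{comm}) and Lemma~\ref{calc}(d),
\[
X_s\le C_0R_1+C\sup_t\|z\|_{s-1}.
\]
The symbol $\pi_ZL_+$ vanishes at $\xi=0$. So the $z$-component of (\ref{lin}) is $\e\partial_tz=-B(V)z+f$ with $\|f\|\le C\e(X_s+1)$. By (\ref{ode}) and interpolation,
\[
\|z\|\le C\e(X_s+1),\qquad\|z\|_{s-1}\le C\e^{1/s}(X_s+1).
\]
For small $\e$ we conclude that $X_s\le C_0R_1+1\le R'$ and $\|z\|\le C\e$. The equation then gives $\e\|\partial_tU\|_{s-1}\le C$.

\medskip\noindent{\bf Step 3.} {\it A fixed point.}
The admissible paths form a nonempty compact convex subset of $\mathcal H=L^2([-T,0]\times\mathbb T^d)$. Let $\mathcal P$ be the projection on this subset. For $\widetilde U\in\mathcal H$ put
\[
V=\mathcal P\widetilde U,\qquad h=\Pi\,\Op_V(W_+)\widetilde U,
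\]
and let $\mathcal T\widetilde U$ be the solution of (\ref{lin}), (\ref{bc}). By Step~2, the range of $\mathcal T$ is relatively compact in $C([-T,0];H^{s-1})$.

If $\widetilde U_j\to\widetilde U$ in $\mathcal H$, then $V_j\to V$ uniformly, because admissible paths are uniformly Lipschitz for fixed $\e$. By Lemma~\ref{calc}(a), $h_j\to h$ in $\mathcal H$. Every limit point of $\mathcal T\widetilde U_j$ solves the limiting problem, whose solution is unique by (\ref{B}). Thus $\mathcal T$ is continuous, and Schauder's theorem gives $U=\mathcal TU$.

\medskip\noindent{\bf Step 4.} {\it The fixed point is admissible.}
Put $u=(y,0)$. Then $\hat W_+U=u+O(\e)$ and $h=\Pi u+O(\e)$ in $L^2$. The set $\B$ is symmetric under $z\mapsto-z$, so $(\Pi u)^Z=0$. The $y$-component of (\ref{lin}) becomes
\[
\e\partial_tu=aN(u)+O(\e)\quad\text{in }L^2 .
\]
For $\varrho(t)=\|N(u)\|=\dist(u,\B)$ this gives
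\[
\frac\e2\frac d{dt}\varrho^2\ge a\varrho^2-C\e\varrho .
\]
Since $\varrho(0)=0$, we have $\varrho\le C\e/a$ on $[-T,0]$.

Thus $N(u)$, $z$ and $\e\partial_tU$ are $O(\e)$ in $L^2$ and bounded in $H^{s-1}$. They are therefore $O(\e^{\theta_0})$ in $L^\infty$. This proves (\ref{small}) and shows that $U$ is admissible for small $\e$. Hence $V=\mathcal PU=U$, and (\ref{lin}) coincides with (\ref{mod}).
\end{proof}

\subsection{\textbf{The limit of the film}}

Put $\Phi^T(y_1)=z(0)$. For $T'>T$, apply Lemma~\ref{diff} and (\ref{A}) with $\lambda=b$ to the difference $w$ of the two solutions on $[-T,0]$. The result is
\[
\|w(t)\|\le Ce^{-b(t+T)/\e}.
\]
So the solutions converge as $T\to\infty$, locally uniformly in $L^2$ and hence in $H^{s-1}$. The limit is an admissible solution of (\ref{mod}) on $(-\infty,0]$ that satisfies (\ref{small}). Call it the {\it past orbit} of $y_1$, and define $\Phi(y_1)$ as its value $z(0)$. This proves (\ref{conv}).

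Let $w$ be the difference of any two admissible solutions on $(-\infty,0]$. Take $\lambda=a$ and let $t_0\to-\infty$ in (\ref{A}) and (\ref{Cc}). Since $w$ is bounded and $a>0$, we obtain
\begin{equation}\label{cone}
\|w(t)\|\le C_0e^{-at/\e}\|w^Y(0)\|\quad(t\le0),\qquad\|w_-(0)\|\le C_0\mu^{1/2}\|w^Y(0)\|.
\end{equation}
In particular, such a solution is determined by $y(0)$. Lemma~\ref{high} with $t_0\to-\infty$ gives, along every past orbit,
\begin{equation}\label{past}
\|(J^sU)_-(t)\|\le1,\qquad\|U(t)\|_s\le C_0(\|y(t)\|_s+1).
\end{equation}
The system (\ref{mod}) is autonomous. By uniqueness, (\ref{past}) and (\ref{off}), we reach the following conclusion: {\it at any time when a past orbit has $y(t)\in\D$, it lies on the graph of $\Phi$ and the added term in {\rm(\ref{mod})} is zero.}

\section{\textbf{Stability and slowness of the manifold}}

\subsection{\textbf{Proof of Theorem \ref{main}}}

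\paragraph{Bounds.} Property (i) is contained in (\ref{small}), (\ref{cone}) and (\ref{past}).

\paragraph{Invariance, stability and slowness.}
Let $U$ be the solution of (\ref{sys}) with data as in (ii). Initially $\|U\|_s\le C_0R$ and $\|z\|_\infty+\e\|\partial_tU\|_\infty\le C_0\eta_1+C\e$.

Consider an interval $[0,T]$ on which $y\in\D$, $\|U\|_s\le R_0$ and $U$ is admissible. There $U$ solves (\ref{mod}), by (\ref{off}). Lemma~\ref{high}, (\ref{ode}) and the equation give
\[
\|U\|_s\le C_0R\le R_0/2,\qquad\|z\|_\infty+\e\|\partial_tU\|_\infty\le C_0\eta_1+C\e\le\eta/2 .
\]
By continuation, the solution exists and keeps these bounds as long as $y\in\D$.

Let $\bar U$ be the past orbit of $y(T)$, shifted so that it ends at time $T$. Put $w=U-\bar U$, so that $w^Y(T)=0$. Let $U^\sharp$ be the past orbit of $y(0)$. Then
\[
w(0)=(U(0)-U^\sharp(0))+(U^\sharp(0)-\bar U(0)).
\]
The first term has norm $d_0$, and (\ref{cone}) applies to the second. Hence
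\[
\|w_-(0)\|\le C_0d_0+C_0\mu^{1/2}\|w(0)\|.
\]
Insert this in (\ref{A}) on $[0,T]$ with $\lambda=b$, and absorb the last term. We find
\begin{equation}\label{track}
\|U(t)-\bar U(t)\|\le C_0e^{-bt/\e}d_0,\qquad0\le t\le T .
\end{equation}
At $t=T$ this is (ii). Points of the graph are allowed as data, since $\|\Phi\|_\infty\le C\e^{\theta_0}\le\eta_1$. If $d_0=0$, then $U$ is a piece of a past orbit, and (\ref{cone}) gives (iii).

\paragraph{Asymptotic phase.}
In view of (\ref{track}), it suffices to show that $\bar y(t)\in\D$ on $[0,T]$. Since $d_0\le C_0\eta$, interpolation gives $\|w\|_\infty\le C\eta^{\theta_0}<1/R$. So $\bar y$ has values in $K$.

Let $[t_0,T]\subset[0,T]$ be the largest interval on which $\|\bar y\|_s\le R$. There both $U$ and $\bar U$ solve (\ref{sys}). With $V=\bar U$ we have $\e\partial_tJ^sw=\hat MJ^sw+f$, where
\begin{gather*}
f=[J^s,\hat M]w+J^s(\Op_U(M)-\Op_{\bar U}(M))U,\\
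\|f\|\le C(\e+\e\|U\|_{s+1}+\|z\|_s)\|w\|_s+C\|w\|_{s-1}.
\end{gather*}
The bound on $\|U\|_{s+1}$ implies $\|z\|_s\le C\eta^{1/(s+1)}$. By interpolation, for small $\eta$ and $\e$,
\[
\|f\|\le\tfrac12\mu_0\|w\|_s+C\|w\|.
\]
Apply (\ref{A}) to $J^sw$ on $[t_0,T]$ with $\lambda=b$. By (\ref{track}), $\Psi\le Cd_0$. Using (\ref{past}) we obtain
\[
\|w(t_0)\|_s\le C_0\|(J^sw)_-(t_0)\|+Cd_0\le C_0(\|U(t_0)\|_s+1).
\]
If the constant in the assumption of (iv) is large enough, this gives $\|\bar y(t_0)\|_s<R$. By continuity in $H^s$, $t_0=0$.

\paragraph{Long waves.}
Fix $y_1\in\D\cap C^\infty$ and $m$. In this paragraph the constants may depend on both. Let $\Phi^{[m]}=\sum_{j\le m}\e^j\Phi_j$. Let $y^\flat(t)$ be the Taylor polynomial of degree $m$ in $t$ of the formal solution of
\[
\partial_ty+\A^Y(y,\Phi^{[m]}(y))=0,\qquad y(0)=y_1 .
\]
Its coefficients are differential expressions in $y_1$, bounded in $C^\infty$ uniformly in small $\e$.

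Choose a short interval $[-t_*,0]$, independent of $\e$. For small $\e$, the path $U^\flat=(y^\flat,\Phi^{[m]}(y^\flat))$ is admissible on this interval and lies in the region (\ref{off}). By (\ref{inv}), it solves (\ref{mod}) with a residual $O(\e^{m+1}+\e|t|^m)$. Compare $U^\flat$ with the past orbit of $y_1$ by Lemma~\ref{diff} and (\ref{A}), with $\lambda=a$:
\[
\|\Phi(y_1)-\Phi^{[m]}(y_1)\|\le Ce^{-at_*/\e}+C\sup_{t\le0}e^{at/\e}(\e^{m+1}+\e|t|^m)=O(\e^{m+1}).
\]
This holds for every $m$, and $\Phi(y_1)$ is bounded in $H^s$. Using more terms and interpolating, we get (v).

\paragraph{Waves of any length.}
By (\ref{small}), past orbits are admissible with $\eta$ replaced by $C\e^{\theta_0}$. So (\ref{cone}) gives $\|w_-(0)\|\le C\e^\theta\|w^Y(0)\|$ for the past orbits of $y$ and $\bar y$, where $\theta=\frac12\min(\theta_0,\frac12)$. The symbol $\pi_Z-\varphi\pi_Y$ vanishes on $E_+$, and so it equals $(\pi_Z-\varphi\pi_Y)L_-W_-$. Hence, at $t=0$,
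\[
\|w^Z-\hat\varphi w^Y\|\le C_0\|w_-\|+C\e\|w\|\le C\e^\theta\|w^Y\|.
\]
By Lemma~\ref{calc}(a) we may replace $V=\bar U(0)$ by $(\bar y,0)$. This proves (vi) and the theorem. \qed

\subsection{\textbf{The spectral gap is necessary}}

We prove Theorem~\ref{nec}. Let $y_*$ be an interior point of $K$. Take $R$ so large that the constant solution $U_*=(y_*,0)$ satisfies the assumptions of (iv) strictly. Property (ii) with $t\to\infty$ gives $\Phi(y_*)=0$.

Let $\e<\e_0$, $k\in\mathbb Z^d\setminus\{0\}$, $M=M(U_*,\e k)$ and $w(t)=e^{tM/\e}w_0$. On any fixed interval $[0,T]$, the solution with data $U_*+\tau\re(w_0e^{ik\cdot x})$ is
\[
U=U_*+\tau\re(w(t)e^{ik\cdot x})+O(\tau^2)\quad\text{in }H^{s+1},\qquad\tau\to0 .
\]
Here $\re$ is the componentwise real part. The $L^2$ norm of $\re(we^{ik\cdot x})$ is a fixed multiple of $|w|$. By (i), $d_0\le C_0\tau|w_0|$.

Suppose that $w_0$ is an eigenvector whose eigenvalue has real part $-c$, with $a<c<b$. Apply (iii) on $[t,T]$ to $U_*$ and to the solution $\bar U$ given by (iv). Divide by $\tau$ and let $\tau\to0$. Then
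\[
e^{-cT/\e}+C_0e^{-bT/\e}\ge C_0^{-1}e^{-a(T-t)/\e}\big(e^{-ct/\e}-C_0e^{-bt/\e}\big).
\]
Fix $t$ so that the last bracket is positive, and let $T\to\infty$. This is a contradiction. The points $\e k$ are dense in $\RR^d$. By continuity, the open strip $-b<\re\lambda<-a$ contains no eigenvalue for any $\xi$ and any $y_*\in K$. So $E_+$ is well defined and continuous.

Now take $v\in E_+$ and $w_0=e^{-TM/\e}v$. Properties (i) and (ii) give, as $\tau\to0$,
\[
|v^Z|\le C_0|v^Y|+C_0e^{-bT/\e}|e^{-TM/\e}v|.
\]
The last term tends to zero as $T\to\infty$. By continuity, $|v^Z|\le C_0|v^Y|$ on $E_+$ for all $\xi$ and all $y_*\in K$. At $\xi=0$ this excludes eigenvalues of $B$ with real part less than $b$. Thus (H2) and the first half of (H3) hold. Onsager symmetry, which has not been used so far, gives the second half. \qed

\section{\textbf{Gases with relaxing internal variables}}

In the first two Examples, the linearization at a local equilibrium has a common normal form. After passing to the frame of the gas and making separate linear changes of $y$ and $z$, it reads
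\begin{equation}\label{nf}
\begin{gathered}
\partial_t\varpi+c\,\nabla\!\cdot u=0,\qquad\partial_tu+\nabla(c\varpi+h\cdot z)=0,\\
\partial_tz+h\,\nabla\!\cdot u=-Bz/\e,\qquad\partial_t\zeta=0 .
\end{gathered}
\end{equation}
Here $c>0$, $h\in\RR^r$, and $B$ is symmetric positive definite with least eigenvalue $\nu$. The variables $\zeta$ are passively convected. The coefficients and the changes of variables depend continuously on $y\in K$. Put
\[
c_f^2=c^2+|h|^2,\qquad\alpha(y)=\frac{h\cdot Bh}{2c_f^2},\qquad\beta(y)=\frac{\nu c^2}{c_f^2}.
\]

\begin{lemma}\label{gas}
If $\max_K\alpha(y)<\min_K\beta(y)$, then {\rm(H2)} and {\rm(H3)} hold. For $r=1$ this inequality is also necessary for {\rm(H2)}.
\end{lemma}

\begin{proof}
The variables $\zeta$ and the transverse velocity give zero eigenvalues with eigenvectors in $Y$. For $\xi\ne0$ the other $r+2$ eigenvalues are the roots of $\det(\lambda+B)F(\lambda)$, where
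\[
F(\lambda)=\lambda^2/|\xi|^2+F_\infty(\lambda),\qquad F_\infty(\lambda)=c^2+\lambda\,h\cdot(\lambda+B)^{-1}h .
\]
Their sum is $-\tr B$. For $-\beta(y)<\lambda<0$ we have $F_\infty\ge c^2-|\lambda||h|^2/(\nu-|\lambda|)>0$, and $F_\infty>0$ also for $\lambda\ge0$. So every real root is at most $-\beta(y)$.

Suppose first that $B=\diag(\nu_i)$ with $0=\nu_0<\nu_1<\dots<\nu_r$, and that all $h_i\ne0$. Then
\[
F_\infty=c_f^2-\sum_i\frac{h_i^2\nu_i}{\lambda+\nu_i}
\]
has one zero $l_i$ in each interval $(-\nu_i,-\nu_{i-1})$, and $\sum l_i=-\tr B+2\alpha(y)$. The function $F$ changes sign in each $(-\nu_i,l_i)$. So there are $r$ real roots in $[-\tr B,-\beta(y)]$, and the two remaining roots have sum at least $-2\alpha(y)$. By continuity this is true for all $B$ and $h$. Since $\alpha(y)<\beta(y)$, these two roots cannot be real. They form a conjugate pair $\lambda_\pm$ with $\re\lambda_\pm\ge-\alpha(y)$. This proves (H2).

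The eigenvectors for $\lambda_\pm$ are
\[
u=\xi/|\xi|,\qquad\varpi=-ic|\xi|/\lambda_\pm,\qquad z=-i|\xi|(\lambda_\pm+B)^{-1}h .
\]
Their $Y$-components are independent, because $\lambda_+\ne\lambda_-$. As $|\xi|\to\infty$ we have $\lambda_\pm/|\xi|\to\pm ic_f$, so the eigenvectors have finite limits with independent $Y$-components. As $\xi\to0$, $E_+$ tends to $Y$. Compactness gives the first half of (H3), and the Onsager symmetry of (\ref{nf}) gives the second.

For $r=1$, the branch that starts at $-\nu$ must belong to $E_-$. As $|\xi|\to\infty$, one root tends to $l_1=-\beta(y)$, and the other two form a conjugate pair whose real parts tend to $-\alpha(y)$. Since $\dim E_-=1$, (H2) forces $\alpha(y)\le\alpha<\beta\le\beta(y)$ on $K$.
\end{proof}

\addcontentsline{toc}{subsection}{\textbf{Example 1: Nonlinear Grad equations and polyatomic gases}}
\subsection*{\textbf{Example 1: Nonlinear Grad equations and polyatomic gases}}

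Let $y=(\rho,u,p)$ with $\rho,p>0$, let $z=\sigma$, and put $D_t=\partial_t+u\cdot\nabla$. For exponents $1<\gamma_e<\gamma_f$ and a smooth collision frequency $\nu(\rho,p)>0$, consider
\begin{equation}\label{grad}
\begin{gathered}
D_t\rho+\rho\nabla\!\cdot u=0,\qquad\rho D_tu+\nabla(p+\sigma)=0,\\
D_tp+k_1\nabla\!\cdot u=0,\qquad D_t\sigma+k_2\nabla\!\cdot u=-\nu\sigma/\e,\\
k_1=\gamma_ep+(\gamma_e-1)\sigma,\qquad k_2=(\gamma_f-\gamma_e)p+(\gamma_f-\gamma_e+1)\sigma .
\end{gathered}
\end{equation}
Near $\sigma=0$ the principal part is symmetric in the increments
\[
\zeta=\delta\rho-\rho\,\delta p/k_1,\qquad\delta u,\qquad\varpi=\delta p/\sqrt{\rho k_1},\qquad\delta\sigma/\sqrt{\rho k_2}.
\]
It has the form (\ref{nf}) with $c^2=k_1/\rho$ and $h^2=k_2/\rho$. The characteristic speeds relative to the gas are $0$ and $\pm c_f$. So (H1) and Onsager symmetry hold. At $\sigma=0$,
\[
\alpha(y)=\nu\,\frac{\gamma_f-\gamma_e}{2\gamma_f},\qquad\beta(y)=\nu\,\frac{\gamma_e}{\gamma_f}.
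\]
Theorems~\ref{main} and \ref{nec} and Lemma~\ref{gas} give a complete answer.

\medskip\noindent
{\it The system {\rm(\ref{grad})} has slow invariant manifolds with properties {\rm(i)--(iv)}, for some $0<a<b$, all $R$ and all small $\e$, if and only if}
\begin{equation}\label{crit}
\frac{\max_K\nu}{\min_K\nu}<\frac{2\gamma_e}{\gamma_f-\gamma_e}.
\end{equation}

For $d=1$, $\gamma_e=5/3$ and $\gamma_f=3$, (\ref{grad}) is the nonlinear ten-moment Grad system of \cite{KG02}. Here $\alpha(y)=2\nu/9$, $\beta(y)=5\nu/9$, and the threshold in (\ref{crit}) is $5/2$. For a constant collision frequency, every $K$ is allowed. For Maxwell molecules $\nu\propto\rho$, so only the density contrast is restricted. By (vi), the summed linear series of \cite{GK96}, evaluated at the local state, is the leading response of the nonlinear closure at every wavelength.

For $d=3$, $\gamma_f=5/3$ and $\gamma_e=(D+2)/D$, (\ref{grad}) is the six-field system for a polyatomic gas with $D>3$ degrees of freedom \cite{ATRS}. The threshold is $3(D+2)/(D-3)$. For a diatomic gas, $D=5$, it equals $21/2$.

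\addcontentsline{toc}{subsection}{\textbf{Example 2: Flow with fast chemical reactions}}
\subsection*{\textbf{Example 2: Flow with fast chemical reactions}}

Let $e(v,\Sigma,m,X)$ be the specific internal energy. Its arguments are the specific volume, the entropy, the conserved composition variables and $r$ extents of reaction. Assume that $e_\Sigma>0$, and that the Hessian of $e$ in $(v,X)$ is positive definite. The equations are
\begin{gather*}
D_tv=v\nabla\!\cdot u,\qquad D_tu=v\nabla e_v,\qquad D_te=ve_v\nabla\!\cdot u,\\
D_tm=0,\qquad D_tX=-\mathsf Le_X/\e,
\end{gather*}
with a smooth symmetric positive definite Onsager matrix $\mathsf L$. Take $y=(v,u,e,m)$ and $z=X-X_{\rm eq}(y)$, where $X_{\rm eq}$ is a smooth solution of $e_X=0$ near $K$. The principal part is the Euler system with convected $\Sigma,m,X$, so (H1) holds.

At equilibrium $\delta\Sigma$ depends only on $\delta y$, and $\delta e_X=e_{XX}z$. In the variable $e_{XX}^{1/2}z$ the linearization is (\ref{nf}), with
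\[
c_f^2=v^2e_{vv},\qquad h=-v\,e_{XX}^{-1/2}e_{Xv},\qquad B=e_{XX}^{1/2}\mathsf L\,e_{XX}^{1/2}.
\]
Therefore Theorem~\ref{main} applies, in any dimension and for any number of reactions, if
\[
\max_K\frac{e_{vX}\mathsf L\,e_{Xv}}{2e_{vv}}<\min_K\ \nu\Big(1-\frac{e_{vX}e_{XX}^{-1}e_{Xv}}{e_{vv}}\Big).
\]
Under this condition the partial equilibrium approximation for the flow is the leading term of an exact reduced description.

\addcontentsline{toc}{subsection}{\textbf{Example 3: Shear waves destroy the manifold}}
\subsection*{\textbf{Example 3: Shear waves destroy the manifold}}

The three-dimensional ten-moment system is symmetrizable \cite{Lev}. In a gas at rest its shear modes satisfy
\[
\lambda^2+\nu\lambda+(p/\rho)|\xi|^2=0 .
\]
The two roots start at $0$ and $-\nu$ and merge at a finite wave number, so (H2) fails. This is the known entanglement of modes in the linear theory \cite{KG02,GK14}. The proof of (H2) in Theorem~\ref{nec} uses only symmetrizability. Hence the nonlinear system has no manifold with properties (i)--(iv), however small the set $K$ is.

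\section{\textbf{What remains open?}}

The manifold is constructed for periodic fields, and it describes a solution only while its hydrodynamic fields stay in a Sobolev ball. It does not describe shock layers. We proved Lipschitz continuity of $\Phi$, but not differentiability. The map $\Phi$ may depend on the auxiliary set $\B$, although by (v) this dependence is smaller than any power of $\e$ at smooth fields.

The theorems concern systems with finitely many fields. They do not apply to the Boltzmann equation. Theorem~\ref{nec} and Example~3 suggest that a large-data manifold for that equation would need a weaker notion of slowness, or a restricted set of hydrodynamic fields.

\end{document}
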